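\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def\e{\varepsilon}
\def\D{\Delta}
\def\g{\gamma}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\cS{\mathcal S}
\def\wt{\widetilde}
\def\M{\widetilde{M}}
\def\MM{\widehat{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Strict inequality between linear drift and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a regular cover $\M$ of a closed Riemannian manifold $M$, the linear drift and the entropy of the Brownian motion satisfy Ledrappier's inequality $\ell^2\le h$. We show, with no hypothesis on the metric, that for an acylindrically hyperbolic deck group the inequality is strict unless the group is word hyperbolic and its boundary is a homology sphere. If in addition $\M$ is contractible, it is strict unless $\M$ is a symmetric space. On a product of three surfaces we construct non-symmetric metrics with $\ell^2=h$.
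\end{abstract}
\maketitle

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n$, and let $\M\to M$ be a connected regular cover with deck group $G$. Write $X_t$ for the Brownian motion generated by the Laplacian $\D$ of $\M$, and $\wt p(t,x,y)$ for its transition density. We are concerned with two almost sure limits, which go back to Guivarc'h \cite{Gu} and Kaimanovich \cite{K1}:
\begin{itemize}
\item the linear drift $\ell:=\lim_{t\to\infty}\frac1t d(X_0,X_t)$,
\item the entropy $h:=\lim_{t\to\infty}-\frac1t\ln \wt p(t,X_0,X_t)$.
\end{itemize}
Ledrappier \cite{L2} proved that every regular cover satisfies
\begin{equation}\label{main}
\ell^2\;\le\;h.
\end{equation}

We sharpen (\ref{main}) when $G$ is acylindrically hyperbolic (the definition is recalled in Section 2). This class contains the non-elementary hyperbolic and relatively hyperbolic groups, and the fundamental groups of closed rank one manifolds of nonpositive curvature and dimension at least two; see \cite{O}. Let $\cd_\Q G$ be the rational cohomological dimension of $G$.

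\medskip
{\bf Theorem A.} {\it Assume that $G$ is acylindrically hyperbolic and that $\cd_\Q G\ge n$. Then
$$\ell^2\;<\;h,$$
unless $\M$ is a symmetric space of negative curvature, in which case $\ell^2=h$.}
\medskip

Neither hypothesis involves the metric. The condition $\cd_\Q G\ge n$ holds if $\M$ is contractible. It also holds if $M$ is oriented and its fundamental class has nonzero image in $H_n(G;\Q)$. Without this condition, equality in (\ref{main}) is still a strong restriction on the group.

\medskip
{\bf Theorem B.} {\it Assume that $G$ is acylindrically hyperbolic. Then $\ell^2<h$, unless $G$ is word hyperbolic and, for some $1\le N\le n-1$, its boundary $\partial G$ is a locally contractible homology $N$-manifold with the integral homology of the sphere $S^N$.}
\medskip

For universal covers in negative curvature, the equality case of (\ref{main}) is settled by the works of Kaimanovich \cite{K1}, Foulon and Labourie \cite{FL}, Benoist, Foulon and Labourie \cite{BFL}, and Besson, Courtois and Gallot \cite{BCG}. Ledrappier \cite{L3} treated nonpositive curvature. The strongest earlier results known to us are the following two.
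\begin{itemize}
\item Ledrappier and Shu \cite{LS}: if $M$ has no focal points, its universal cover satisfies $\ell^2=h$ only if it is symmetric.
\item Zimmer \cite{Z}: if $M$ has no conjugate points and its universal cover is a visibility manifold, the same conclusion follows from the stronger equality $4\lambda=v^2$ (see below for the notation).
\end{itemize}
In Theorem A the absence of conjugate points is part of the conclusion, and so are the Gromov hyperbolicity and the simple connectivity of $\M$. The last step of our proof is an application of Zimmer's theorem on asymptotically harmonic manifolds, which rests on \cite{FL}, \cite{BFL} and \cite{BCG}.

\medskip

Let $v$ denote the exponential growth rate of the volume of balls in $\M$, and $\lambda$ the bottom of the spectrum of $-\D$ on $L^2(\M)$. One has $4\lambda\le h\le \ell v\le v^2$ (\cite{L1}, \cite{Gu}, \cite{L2}). The next statement holds for all deck groups.

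\medskip
{\bf Theorem C.} {\it For every regular cover, $\ell^2=h$ if and only if $4\lambda=h$.}
\medskip

Together with \cite{LS}, it shows that $4\lambda=h$ characterizes locally symmetric spaces among closed manifolds without focal points. This was left open in \cite{L3} and \cite{LS}. Theorems A and C also give at once:

\begin{cor}
Under the hypotheses of Theorem A, if $\M$ is not a symmetric space of negative curvature, then $\max\{\ell^2,4\lambda\}<h<v^2$ and $\ell<v$.
\end{cor}

The hypothesis on the group cannot be removed from Theorem A. The same example shows that the theorem of \cite{LS} does not extend to all metrics on aspherical manifolds.

\medskip
{\bf Theorem D.} {\it On a product of three closed hyperbolic surfaces there are metrics, arbitrarily $C^\infty$-close to the product metric, which are not locally symmetric and whose universal covers satisfy $4\lambda=\ell^2=h=v^2=3$.}
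\medskip

The hypothesis on $\cd_\Q G$ cannot be removed either, since the product of a symmetric space with a closed manifold satisfies $\ell^2=h$. We do not classify the metrics with $\ell^2=h$ when $N<n-1$ in Theorem B, nor when $G$ is not acylindrically hyperbolic.

\medskip

By \cite{L2}, equality in (\ref{main}) produces a measured family of smooth horofunctions with constant Laplacian. The difference of two of them is harmonic, and its gradient is tangent to the level sets of their sum. Conservation of flux then shows that if the sublevel sets of the sum have one bounded cross-section, all their cross-sections are uniformly bounded. Acylindricity provides the first cross-section, and an integration by parts shows that any two points of $\M$ lie in one of these tubes. Section 1 reduces Theorems A and B to three propositions. Section 2 contains the estimate on Brownian paths that we need, and the propositions are proved in Sections 3 to 5. Sections 6 and 7 deal with Theorems C and D.

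\section{Opposite horofunctions}

Fix $x_0\in\M$ and a bounded Borel fundamental domain $M_0\ni x_0$ whose boundary has zero volume. From now on $X_0$ is uniformly distributed in $M_0$. For $y\in\M$ put $\xi_y=d(y,\cdot)-d(y,x_0)$. The Busemann compactification $\MM$ is the closure of $\{\xi_y\}$ for locally uniform convergence, and $G$ acts on it by $g\xi=\xi\circ g^{-1}-\xi(g^{-1}x_0)$.

We recall what we use from \cite{L2}. A harmonic probability measure $m$ on $X_M=G\backslash(\M\times\MM)$, in the sense of Garnett \cite{Ga}, projects to the normalized volume of $M$. It lifts to a $G$-invariant measure
$$\frac1{\vol M}\,k_\xi(x)\,dx\,d\nu(\xi),$$
where the $k_\xi$ are positive harmonic functions with $k_\xi(x_0)=1$. Set
$$\ell(m)=-\int\langle\nabla\xi,\nabla\ln k_\xi\rangle\,dm,\qquad k(m)=\int\|\nabla\ln k_\xi\|^2dm .$$
The following facts are in \cite[Sections 1, 3 and 4]{L2}.
\begin{itemize}
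\item[(a)] The map $m\mapsto\ell(m)$ is linear, and $\ell(m)\le\ell$. If $m$ is ergodic, then $\ell(m)^2\le k(m)\le h$, and equality in the first inequality forces $\nabla\ln k_\xi=-\ell(m)\nabla\xi$ almost everywhere.
\item[(b)] Let $m_T$ be the law in $X_M$ of $(X_0,\xi_{X_t})$, where $t$ is uniform in $[0,T]$. Every limit point $m_\infty$ of $m_T$, as $T\to\infty$, is harmonic and satisfies $\ell(m_\infty)=\ell$.
\end{itemize}

An acylindrically hyperbolic group is not amenable, so that $h\ge4\lambda>0$ for such a group \cite{Bro}. {\it Until the end of Section 5 we assume that $\ell^2=h>0$, and we scale the metric so that $\ell=h=1$.} Let
$$\cS=\{\xi\in\MM:\ \xi\text{ is smooth},\ \|\nabla\xi\|=1,\ \D\xi=1\}.$$
This set is $G$-invariant. By elliptic regularity it is compact, and convergence in $\cS$ is $C^\infty$ convergence on compact sets. For $\xi\in\cS$ and $s\in\R$,
\begin{equation}\label{eigen}
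\D e^{s\xi}=s(s+1)e^{s\xi}.
\end{equation}
Let $\g_{x,\xi}:\R\to\M$ be the integral curve of $-\nabla\xi$ with $\g_{x,\xi}(0)=x$. It has unit speed and the $1$-Lipschitz function $\xi$ decreases along it at unit rate, so it is a globally minimizing geodesic.

Fix a measure $m_\infty$ as in (b). By (a), almost every ergodic component $m$ of $m_\infty$ has $\ell(m)=k(m)=1$. For such a component $k_\xi=e^{-\xi}$ and $\int\|\nabla\xi\|^2dm=1$, so almost every $\xi$ belongs to $\cS$. Therefore $m_\infty$ is described by a probability measure $\nu$ on $\cS$ such that
\begin{equation}\label{density}
d\nu_x(\xi):=e^{-\xi(x)}d\nu(\xi)\quad\text{satisfies}\quad \nu_x(\cS)=1,\quad g_*\nu_x=\nu_{gx}.
\end{equation}
These identities hold for almost every $x$, hence for every $x$ by continuity.

For $\xi,\eta\in\cS$ with $\inf(\xi+\eta)>-\infty$, define
$$P=P_{\xi,\eta}=\xi+\eta-\inf_{\M}(\xi+\eta),\qquad u=u_{\xi,\eta}=\xi-\eta .$$
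We say that $\xi$ and $\eta$ are {\it opposite at} $x$ if $P(x)=0$. Given $\psi:\N\to(0,\infty)$, we say that the pair $(\xi,\eta)$ is {\it $\psi$-thin} if $\inf(\xi+\eta)>-\infty$ and, for every integer $R\ge1$,
\begin{equation}\label{thin}
P(x)<R,\ \ P(y)<R\quad\Longrightarrow\quad d(x,y)\le\psi(R)\big(1+|u(x)-u(y)|\big).
\end{equation}
The set $E_\psi\subset\cS\times\cS$ of $\psi$-thin pairs is symmetric and $G$-invariant. It is Borel, because (\ref{thin}) can be tested on a countable dense subset of $\M$.

Theorems A and B follow from the next three statements, in which $G$ is assumed to be acylindrically hyperbolic.

\begin{prop}\label{pairs}
There is a function $\psi$ such that $\nu\otimes\nu(E_\psi)>0$.
\end{prop}

\begin{prop}\label{opposite}
There is a nonempty compact $G$-invariant set $B\subset\cS$ such that, for all $x\in\M$ and $\eta\in B$, some $\xi\in B$ with $(\xi,\eta)\in E_\psi$ is opposite to $\eta$ at $x$. Moreover $\M$ is Gromov hyperbolic.
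\end{prop}

A closed manifold without conjugate points is {\it asymptotically harmonic} if the Busemann functions of its universal cover are $C^2$ and all have the same constant Laplacian.

\begin{prop}\label{boundary}
For some $1\le N\le n-1$, the boundary $\partial G$ is a locally contractible homology $N$-manifold with the homology of $S^N$. If $N=n-1$, then $\M$ is simply connected, $M$ has no conjugate points, and $M$ is asymptotically harmonic.
\end{prop}

Since $G$ is quasi-isometric to $\M$, Theorem B is contained in Propositions \ref{opposite} and \ref{boundary}.

To obtain Theorem A, recall that for a hyperbolic group $\cd_\Q G$ is the largest $j$ with $H^j(G;\Q G)\ne0$, and that $H^j(G;\Q G)$ is the reduced \v Cech cohomology group $\check H^{j-1}(\partial G;\Q)$ \cite{BM}. So $\cd_\Q G=N+1$, and the hypothesis $\cd_\Q G\ge n$ gives $N=n-1$. Zimmer \cite[Theorem 1]{Z} proved that a closed asymptotically harmonic manifold with Gromov hyperbolic universal cover is flat or is a rank one locally symmetric space of noncompact type. The flat case is excluded by $h>0$. Conversely, it is classical that symmetric spaces of negative curvature satisfy $\ell^2=h$ (see \cite{LS}).

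\section{Bottlenecks between Brownian paths}

In this section we show that almost minimizing paths between two independent Brownian particles pass close to $x_0$. This is a qualitative Brownian version of the deviation inequalities of Mathieu and Sisto \cite{MS}, and the idea of combining acylindricity with linear progress is theirs. We prove the form that we need.

By \cite[Theorem 1.2]{O}, $G$ is acylindrically hyperbolic if and only if it has a possibly infinite generating set whose Cayley graph $Y$ is Gromov hyperbolic, has more than two boundary points, and satisfies the following. For each $\e>0$ there is $R(\e)$ such that, whenever $d_Y(g,g')\ge R(\e)$, the number of elements of $G$ moving both $g$ and $g'$ by at most $\e$ is bounded in terms of $\e$.

Write $|g|=d_Y(1,g)$ and $(g|g')=\frac12(|g|+|g'|-d_Y(g,g'))$. Choose $\delta>0$ so that, for all $g,g',g''\in G$,
\begin{equation}\label{hyp}
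(g|g'')\ge\min\{(g|g'),(g'|g'')\}-\delta .
\end{equation}
For $z\in\M$, let $[z]$ be the element $g$ such that $z\in gM_0$. There is $\kappa\ge1$ with $d_Y([z],[z'])\le\kappa(d(z,z')+1)$ for all $z,z'$.

\begin{lem}\label{cross}
For every $L\ge1$ there is $D\ge1$ with the following property. Let $e\in G$, $H(z)=([z]\,|\,e)$ and $r\ge D$. Let $\alpha_1,\alpha_2$ be paths in $\M$ of length at most $Lr$, each going from $\{H\le r\}$ to $\{H\ge2r\}$. Then $\alpha_1$ contains a point $z$ with $H(z)\ge r$ and $d(z,\alpha_2)\le D$.
\end{lem}

\begin{proof}
Put $V(z)=|[z]|-H(z)$. We have $|H(z)-H(z')|\le d_Y([z],[z'])$, and (\ref{hyp}) gives
\begin{equation}\label{h1}
d_Y([z],[z'])\le V(z)+V(z')+|H(z)-H(z')|+2\delta .
\end{equation}
If $H(z')>H(z)+\delta$, then (\ref{hyp}) gives $([z]|[z'])\le H(z)+\delta$. Since $([z]|[z'])\ge|[z]|-d_Y([z],[z'])$, we obtain
\begin{equation}\label{h2}
H(z')>H(z)+\delta\quad\Longrightarrow\quad V(z)\le d_Y([z],[z'])+\delta .
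\end{equation}
Set
$$b=2\kappa+\delta+1,\qquad K=24Lb,\qquad \e=2\kappa(K+1)+2\kappa+4\delta,$$
and choose an integer $q\ge1$ with $qb-2\kappa\ge R(2\e)$. We take $D>2b(q+1)$.

Parametrize $\alpha_i$ by arclength, and keep it constant after its end. For $0\le j\le J:=\lfloor r/b\rfloor$, let $t^i_j$ be the first integer time at which $H\circ\alpha_i\ge r+jb$, and let $z^i_j=\alpha_i(t^i_j)$. The times $t^i_j$ are nondecreasing in $j$ and at most $2Lr$, and
$$r+jb\le H(z^i_j)\le r+jb+2\kappa .$$
For $0\le j\le J-q-1$, consider the six conditions
$$t^i_{j+1}-t^i_j\le K,\qquad t^i_{j+q+1}-t^i_{j+q}\le K,\qquad t^i_{j+q}-t^i_j\le qK\qquad(i=1,2).$$
Each fails for at most $2Lr/K=r/(12b)$ values of $j$. As $J-q>r/(2b)$, some $j$ satisfies all six. For this $j$, (\ref{h2}) and (\ref{h1}) yield
$$d_Y([z^1_j],[z^2_j])\le\e,\qquad d_Y([z^1_{j+q}],[z^2_{j+q}])\le\e .$$

Put $g_i=[z^i_j]^{-1}[z^i_{j+q}]$ and $g=[z^1_j]^{-1}[z^2_j]$. Since $d(z^i_j,z^i_{j+q})\le qK$, the elements $g_1,g_2$ lie in a finite set depending only on $L$. Also $|g_2|\ge qb-2\kappa\ge R(2\e)$, and
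$$|g|\le\e,\qquad d_Y(g_1,gg_2)\le\e .$$
If $\bar g$ satisfies the same two inequalities, then $\bar g^{-1}g$ moves both $1$ and $g_2$ by at most $2\e$. So each pair $(g_1,g_2)$ leaves finitely many possibilities for $g$. Hence $d(z^1_j,z^2_j)$ is bounded in terms of $L$. We take $z=z^1_j$ and increase $D$ accordingly.
\end{proof}

Let $X'$ be an independent copy of $X$.

\begin{lem}\label{progress}
There are $a>0$, $C_0\ge1$ and an event $\Omega$ of probability at least $1/2$ on which, for all $t\ge s\ge C_0$ and $t'\ge C_0$,
$$d(x_0,X_s)\le2s,\qquad ([X_s]\,|\,[X_t])\ge as/2,\qquad ([X_t]\,|\,[X'_{t'}])\le C_0,$$
and on which the first two inequalities also hold for $X'$.
\end{lem}

\begin{proof}
The projection of $X$ to $M$ is stationary and ergodic, and $\sup_{t\le1}d(X_0,X_t)$ is integrable. So, almost surely, $\sup_{j\le t\le j+1}d(X_j,X_t)=o(j)$ and, by the subadditive ergodic theorem, $|[X_t]|/t$ tends to a constant $a\ge0$.

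We use Doeblin's regeneration argument. Choose $\theta\in(0,1)$ with $\wt p(1,x,y)\ge2\theta/\vol M$ for $x,y\in M_0$. The chain $(X_j)_{j\ge0}$ can be generated by tossing an independent coin at each step. With probability $\theta$ the next position is uniform in $[X_j]M_0$. Otherwise it is drawn from the residual kernel, which is positive and $G$-invariant. Let $T_1<T_2<\cdots$ be the times at which the position was drawn uniformly. Then $T_i/i\to1/\theta$, and $[X_{T_i}]$ is a random walk on $G$ whose increments are independent and identically distributed, with full support.

Maher and Tiozzo \cite[Theorems 1.1 and 1.2]{MT} proved that, for a non-elementary action of a countable group on a separable hyperbolic space, such a walk almost surely escapes at least linearly and converges to the boundary, and that its limit has a non-atomic law. In particular $a>0$.

Almost surely, $([X_s]|[X_t])=as+o(s)$ uniformly for $s\le t\le s+1$. Iterating (\ref{hyp}) along any finite sequence $g_0,\dots,g_J$ gives the two bounds
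$$(g_0|g_J)\ge\min_i\,(g_i|g_{i+1})-\delta\lceil\log_2J\rceil,\qquad (g_0|g_J)\ge\min_i\big((g_i|g_{i+1})-(i+1)\delta\big).$$
The first shows that $([X_s]|[X_t])\ge as-o(s)$ for $s\le t\le2s$. The second, applied at the times $s,2s,4s,\dots,t$, shows that $([X_s]|[X_t])\ge as/2$ for all $t\ge s$ once $s$ is large.

Thus $[X_t]$ converges in $\partial Y$, necessarily to the limit of the random walk. The limits of $[X_t]$ and $[X'_t]$ are almost surely distinct, so $([X_t]|[X'_{t'}])$ stays bounded for large $t,t'$. Finally $d(x_0,X_s)/s\to\ell=1$. All the inequalities therefore hold with an almost surely finite random constant in place of $C_0$, and the lemma follows.
\end{proof}

The {\it excess} of a path is its length minus the distance between its endpoints. The excess of a subpath is at most that of the path.

\begin{lem}\label{neck}
There is $C_1$ such that on $\Omega$, for all $T\ge2C_0$, $t,t'\in[T/2,T]$ and $R\ge0$, every path from $X'_{t'}$ to $X_t$ with excess at most $R$ comes within distance $C_1(R+1)$ of $x_0$.
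\end{lem}

\begin{proof}
Let $\alpha$ be such a path. Put $H(z)=([z]|[X_t])$ and $H'(z)=([z]|[X'_{t'}])$. By (\ref{hyp}) and Lemma \ref{progress},
\begin{equation}\label{two}
\min\{H,H'\}\le C_0+\delta\quad\text{on }\M .
\end{equation}
Let $A=1+8/a$, let $D$ be given by Lemma \ref{cross} for $L=5A$, and set
$$r_*=\max\{R,\,D,\,C_0+\delta,\,aC_0\}.$$
Call $r$ {\it good} if $\alpha$ contains points $z,z'$, both within distance $Ar$ of $x_0$, with $H(z)\ge r$ and $H'(z')\ge r$. The endpoints of $\alpha$ show that $aT/4$ is good.

Suppose that $r\ge r_*$, that $2r\le aT/4$, and that $2r$ is good, with points $z,z'$. We claim that $r$ is good. The subpath $\alpha_1$ between $z'$ and $z$ has length at most $4Ar+R\le Lr$. By (\ref{two}), it goes from $\{H\le r\}$ to $\{H\ge2r\}$. The time $s=4r/a$ lies in $[C_0,t]$. So a minimizing geodesic $\alpha_2$ from $x_0$ to $X_s$ has length at most $8r/a$, and it goes from $\{H=0\}$ to $\{H\ge2r\}$. Lemma \ref{cross} gives a point of $\alpha$ at which $H\ge r$ and whose distance to $x_0$ is at most $8r/a+D\le Ar$. The same argument applies to $H'$, and the claim follows.

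By repeated halving we find a good $r<2r_*$. Hence $\alpha$ comes within distance $2Ar_*$ of $x_0$.
\end{proof}

\section{Proof of Proposition \ref{pairs}}

For $C>0$, let $F_C$ be the closed set of pairs $(\xi,\eta)\in\MM\times\MM$ such that, for all $z\in\M$,
\begin{equation}\label{proper}
\xi(z)+\eta(z)\ge-C,\qquad d(x_0,z)\le C\big(1+\max\{\xi(z),\eta(z),0\}\big).
\end{equation}
We first show that $\nu\otimes\nu(F_C)>0$ for some $C$.

Let $y=X_t$ and $y'=X'_{t'}$ be as in Lemma \ref{neck}. Taking $R=0$, we get $d(y,y')\ge d(x_0,y)+d(x_0,y')-2C_1$. Hence $\xi_y+\xi_{y'}\ge-2C_1$ everywhere. Given $z$, put $S=\max\{\xi_y(z),\xi_{y'}(z),0\}$. The broken geodesic through $y',z,y$ has excess at most $2S+2C_1$. It therefore contains a point $w$ with $d(x_0,w)\le C_1(2S+2C_1+1)$. If $w$ lies between $z$ and $y$, then
$$d(z,w)=\xi_y(z)-\xi_y(w)\le S+d(x_0,w),$$
and the other case is symmetric. So $(\xi_y,\xi_{y'})\in F_C$ for a constant $C$ depending only on $C_1$.

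Let $\bar\nu_T$ be the law of $\xi_{X_t}$ for $t$ uniform in $[0,T]$. We have shown that $\bar\nu_T\otimes\bar\nu_T(F_C)\ge1/8$ for $T\ge2C_0$. Since $\partial M_0$ has zero volume, $\bar\nu_T$ converges weakly, along the sequence defining $m_\infty$, to $\bar\nu=\frac1{\vol M}\int_{M_0}\nu_x\,dx$. As $F_C$ is closed, $\bar\nu\otimes\bar\nu(F_C)\ge1/8$. The measures $\bar\nu$ and $\nu$ are equivalent, so $\nu\otimes\nu(F_C)>0$.

\begin{lem}\label{flux}
Every pair $(\xi,\eta)\in F_C\cap(\cS\times\cS)$ is $\psi$-thin for some $\psi$.
\end{lem}

\begin{proof}
The definition of $\cS$ gives
$$\D u=0,\qquad\langle\nabla u,\nabla P\rangle=\|\nabla\xi\|^2-\|\nabla\eta\|^2=0 .$$
Let $R\ge0$. Since $M$ is compact, there is $c(R)>0$ such that two unit speed geodesics from the same point, whose initial vectors differ by less than $c(R)$, are within distance $1$ at time $R+1$. If $P(x)\le R$ and $\|\nabla u(x)\|<c(R)$, this applies to $\g_{x,\xi}$ and $\g_{x,\eta}$. It gives
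$$P(\g_{x,\xi}(R+1))\le R-2(R+1)+1<0,$$
which is impossible. Therefore
\begin{equation}\label{grad}
\|\nabla u\|\ge c(R)\quad\text{on }\{P\le R\}.
\end{equation}

The vector field $W=\nabla u/\|\nabla u\|^2$ is thus smooth on $\M$. It annihilates $P$ and is bounded on each sublevel set of $P$, so it has a complete flow $\Psi_\tau$, with
$$P\circ\Psi_\tau=P,\qquad u\circ\Psi_\tau=u+\tau .$$
This flow preserves the measure $\|\nabla u\|^2dx$, because $\dv(\|\nabla u\|^2W)=\D u=0$. It also identifies $\M$ with $\{u=0\}\times\R$, so the hypersurface $\{u=0\}$ is connected.

By (\ref{proper}), the sets $\{|u|\le2,\ P\le R\}$ are compact. Fix $R$, and choose a compact connected subset $K$ of $\{u=0\}$ containing $\{u=0,\ P\le R\}$. Let $R'=2+\max_KP$. Both $u$ and $P$ are $2$-Lipschitz, so the $1$-neighborhood of $\Psi_\tau K$ is contained in
$$U_\tau=\{|u-\tau|\le2,\ P\le R'\}=\Psi_\tau U_0 .$$
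By (\ref{grad}),
$$\vol U_\tau\le c(R')^{-2}\int_{U_\tau}\|\nabla u\|^2dx=c(R')^{-2}\int_{U_0}\|\nabla u\|^2dx<\infty .$$
A connected set of diameter greater than $2j$ contains the centers of $j$ disjoint open unit balls, and the volumes of unit balls in $\M$ are bounded below. So the diameter of $\Psi_\tau K$ has a bound $D_R$ independent of $\tau$.

Now let $P(x),P(y)<R$. The flow carries $y$ to the level $\{u=u(x)\}$ along a path of length at most $|u(x)-u(y)|/c(R)$. The point reached lies in $\Psi_{u(x)}K$, and so does $x$. Hence (\ref{thin}) holds with $\psi(R)=D_R+1/c(R)$.
\end{proof}

For each $R$, the best constant in (\ref{thin}) is thus a finite Borel function on $F_C\cap(\cS\times\cS)$. Choose $\psi(R)$ so large that this function exceeds $\psi(R)$ on a set of measure at most $2^{-R-1}\nu\otimes\nu(F_C)$. Then $\nu\otimes\nu(E_\psi)\ge\frac12\nu\otimes\nu(F_C)>0$. \qed

\section{Proof of Proposition \ref{opposite}}

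For $\eta\in\cS$, let $E^\eta=\{\xi:(\xi,\eta)\in E_\psi\}$. For an integer $s\ge1$, consider
$$w_s(x,\eta)=\int_{E^\eta}e^{-sP_{\xi,\eta}(x)}d\nu_x(\xi).$$
This is modeled on the classical intertwining integrals of symmetric spaces. By (\ref{density}), $w_s(gx,g\eta)=w_s(x,\eta)$ for $g\in G$.

\begin{lem}\label{const}
For $\nu$-almost every $\eta$ and all $s$, the function $w_s(\cdot,\eta)$ is constant.
\end{lem}

\begin{proof}
Write $w=w_s(\cdot,\eta)$. Then
$$e^{s\eta(x)}w(x)=\int_{E^\eta}e^{s\inf(\xi+\eta)}e^{-(1+s)\xi(x)}d\nu(\xi).$$
We have $\inf(\xi+\eta)\le0$, and $\cS$ is compact in the $C^\infty$ topology. So we may differentiate under the integral, and the derivatives of $w$ are locally bounded uniformly in $\eta$. By (\ref{eigen}), the right-hand side and $e^{s\eta}$ both satisfy $\D f=s(s+1)f$. Hence
$$\D w+2s\langle\nabla\eta,\nabla w\rangle=0 .$$
The vector field
$$Z(x)=\int\Big(\nabla(w^2)+(1+2s)w^2\nabla\eta\Big)(x)\;e^{-\eta(x)}d\nu(\eta)$$
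is smooth and $G$-invariant. Since $\dv(e^{-\eta}\nabla\eta)=0$,
$$\dv Z=\int\Big(\D(w^2)+2s\langle\nabla\eta,\nabla(w^2)\rangle\Big)d\nu_x(\eta)=2\int\|\nabla w\|^2d\nu_x(\eta).$$
The integral of $\dv Z$ over $M$ is zero. So this nonnegative function vanishes on $\M$, and the lemma follows from Fubini's theorem.
\end{proof}

The set $\mathcal A=\{\eta:\nu(E^\eta)>0\}$ is $G$-invariant, and $\nu(\mathcal A)>0$ by Proposition \ref{pairs}. Let $B$ be the support of the restriction of $\nu$ to $\mathcal A$. It is nonempty, compact and $G$-invariant. By Fubini's theorem and the symmetry of $E_\psi$, almost every pair in $E_\psi$ has both entries in $B$.

Let $\eta\in\mathcal A\cap B$ satisfy $\nu(E^\eta\setminus B)=0$ and the conclusion of Lemma \ref{const}. Such $\eta$ are dense in $B$. The essential infimum
$$\operatorname*{ess\,inf}_{\xi\in E^\eta}P_{\xi,\eta}(x)=-\lim_{s\to\infty}\frac1s\ln w_s(x,\eta)$$
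does not depend on $x$. For each $\e>0$, the sets $\{\xi\in E^\eta:P_{\xi,\eta}(x)<\e\}$ cover $E^\eta$ as $x$ ranges over a countable dense subset of $\M$. One of them has positive measure. So the essential infimum is $0$, for every $x$.

Now let $\eta\in B$ and $x\in\M$ be arbitrary. By the above and by compactness, there are pairs $(\xi_j,\eta_j)\in E_\psi\cap(B\times B)$ converging to some $(\xi,\eta)$, with $P_{\xi_j,\eta_j}(x)\to0$. The nonnegative functions $P_{\xi_j,\eta_j}$ converge pointwise to $\xi+\eta-\xi(x)-\eta(x)$. This function is therefore $P_{\xi,\eta}$, and it vanishes at $x$. Condition (\ref{thin}) passes to the limit, because its hypotheses are strict inequalities. This proves the first assertion of the proposition.

\medskip

We next show that any two points $x,y\in\M$ lie in the zero set of $P$ for a single $\psi$-thin pair. The maximization used here is the one by which Biswas \cite{Bi} compares antipodal metrics. Let $\rho=\max_{\xi\in B}|\xi(x)-\xi(y)|$. After exchanging $x$ and $y$ if necessary, choose $\xi\in B$ with $\xi(x)-\xi(y)=\rho$. Choose $\eta\in B$ opposite to $\xi$ at $x$, with $(\xi,\eta)\in E_\psi$. Then
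$$0\le P(y)=P(y)-P(x)=-\rho+\eta(y)-\eta(x)\le0 .$$
So $P(y)=0$ and $\eta(y)-\eta(x)=\rho$.

The function $P$ is nonincreasing along $\g_{x,\xi}$, so it vanishes at $y'=\g_{x,\xi}(\rho)$. As $\xi(y')=\xi(y)$, we get $u(y')=u(y)$, and (\ref{thin}) gives $d(y,y')\le\psi(1)$. Thus $d(x,y)\le\rho+\psi(1)$.

Let $q>0$, put $q'=q+\psi(1)$, and let $z$ satisfy $d(x,z)+d(z,y)\le d(x,y)+q$. Then $d(x,z)+d(z,y)\le\rho+q'$. Since $\xi$ and $\eta$ are $1$-Lipschitz,
\begin{align*}
-d(x,z)&\le\xi(z)-\xi(x)\le-d(x,z)+q',\\
d(x,z)-q'&\le\eta(z)-\eta(x)\le d(x,z).
\end{align*}
Hence $P(z)\le q'$ and $|u(z)-u(x)+2d(x,z)|\le2q'$. By (\ref{thin}), two such points $z,z'$ with $|d(x,z)-d(x,z')|\le q$ are at a distance bounded in terms of $q$ and $\psi$ alone.

It follows that, for each $q$, any two $(1,q)$-quasigeodesics of $\M$ with the same endpoints stay within a uniformly bounded distance of each other. A geodesic space with this property is Gromov hyperbolic. This is Pomroy's extension of Papasoglu's bigon criterion, proved in the appendix of \cite{CN}. \qed

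\section{Proof of Proposition \ref{boundary}}

The group $G$ is now non-elementary hyperbolic, and $\partial G$ is the Gromov boundary of $\M$. The Gromov product of $y,z\in\M$ at $x_0$ equals $\frac12(d(x_0,y)-\xi_z(y))$. This gives the usual continuous equivariant map $\pi:B\to\partial G$, characterized by the property that $y_j\to\pi(\xi)$ whenever $\xi(y_j)\to-\infty$. It is onto, since $G$ acts minimally on $\partial G$.

It is also one-to-one. Indeed, by Ancona's theorem \cite[Chapter V]{A}, on a Gromov hyperbolic manifold of bounded geometry with $\lambda>0$, the Martin compactification is the Gromov compactification and all its boundary points are minimal. For $\xi\in B$, the measure representing the positive harmonic function $e^{-\xi}$ is the law of the limit of the corresponding Doob transform, started at $x_0$. This diffusion has generator $\D-2\langle\nabla\xi,\nabla\,\cdot\,\rangle$. Along it, $\xi$ is a real Brownian motion with drift $-1$, so the diffusion converges to $\pi(\xi)$. Hence $e^{-\xi}$ is the Martin kernel at $\pi(\xi)$, and $\pi(\xi)$ determines $\xi$.

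We identify $B$ with $\partial G$. The geodesic $\g_{x,\xi}$ ends at $\xi$, so
$$j_x:B\to T^1_x\M,\qquad j_x(\xi)=-\nabla\xi(x),$$
is a topological embedding into a sphere of dimension $n-1$. Horofunctions that are opposite at $x$ have opposite gradients at $x$. By Proposition \ref{opposite}, we may therefore define an involution of $B$ by
$$\iota_x(\xi)=j_x^{-1}(-j_x(\xi))=\g_{x,\xi}(-\infty).$$
The map $(x,\xi)\mapsto\iota_x\xi$ has closed graph and compact target, so it is continuous.

Suppose that $x_i\to\eta\in B$ and $\xi_i\to\xi\ne\eta$. By hyperbolicity, the rays $\g_{x_i,\xi_i}([0,\infty))$ contain points $y_i$ lying in a fixed compact set. The ray from $y_i$ to $\iota_{y_i}\xi_i=\iota_{x_i}\xi_i$ passes through $x_i$. Therefore
\begin{equation}\label{far}
\iota_{x_i}\xi_i\to\eta .
\end{equation}
If $y$ is a limit point of $(y_i)$, then $\iota_y\xi=\eta$. So any two distinct points of $B$ are exchanged by some $\iota_y$, and $B$ is topologically homogeneous.

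Take $\xi\ne\eta$ and $y$ with $\iota_y\xi=\eta$, and let $\g=\g_{y,\xi}$. The homeomorphisms
$$\tau_t=\iota_{\g(0)}\circ\iota_{\g(t)},\qquad t\ge0,$$
fix $\xi$ and $\eta$, and $\tau_0$ is the identity. Since $\g(t)\to\xi$, (\ref{far}) shows that $\tau_t$ converges to the constant $\eta$ uniformly on compact subsets of $B\setminus\{\xi\}$. So $(\tau_t)_{0\le t\le\infty}$ contracts $B\setminus\{\xi\}$ to $\eta$ and keeps $\eta$ fixed. In particular $B$ is locally contractible at $\eta$, which was arbitrary.

A compact locally contractible subset of a sphere is a Euclidean neighborhood retract (ENR), by Borsuk's theorem, so $B$ has finitely generated homology. Since $B\setminus\{\xi\}$ is contractible,
\begin{equation}\label{local}
H_*(B,B\setminus\{\xi\})\cong\wt H_*(B).
\end{equation}
By a theorem of Bredon and Bryant (\cite{Bry}; see also \cite{HR}), a homogeneous ENR of dimension $N$ with finitely generated local homology groups is a homology $N$-manifold. So $B$ is a homology $N$-manifold, and by (\ref{local}) it has the homology of $S^N$. We have $N\ge1$ because $B$ is an infinite compact ENR, and $N\le n-1$ because $j_x$ is an embedding.

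\medskip

Assume that $N=n-1$. A compact ENR properly contained in $S^{n-1}$ is a retract of a proper open subset, so it has no homology in degree $n-1$. Hence $j_x$ is onto, for every $x$. Every geodesic of $\M$ is then some $\g_{x,\xi}$, and is globally minimizing. So there are no conjugate points, $\exp_x$ is a diffeomorphism, and $\M$ is simply connected.

It remains to identify the Busemann function of a geodesic $\g=\g_{x,\xi}$. For $z\in\M$, every limit of the segments from $z$ to $\g(t)$, as $t\to\infty$, is a ray ending at $\xi$. As $j_z$ is onto, the only such ray is $\g_{z,\xi}$. So the gradients of the functions $d(\g(t),\cdot)-t$ converge pointwise and boundedly to $\nabla\xi$. The Busemann function of $\g$ is therefore $\xi-\xi(x)$, which is smooth and has Laplacian $1$. \qed

\section{Proof of Theorem C}

We return to an arbitrary regular cover. If $h=0$, both equalities hold, so assume $h>0$.

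If $\ell^2=h$, scale so that $h=1$. We saw in Section 1, with no hypothesis on $G$, that $\cS$ is nonempty. By (\ref{eigen}), $e^{-\xi/2}$ is a positive solution of $\D f=-f/4$ for $\xi\in\cS$. So $\lambda\ge1/4$, and $4\lambda=h$.

For the converse we examine the equality case in the inequality $4\lambda\le h$ of \cite{L1}, on a suitable lamination. Let $\mathcal E$ be the set of positive functions $\phi$ with $\D\phi=-\lambda\phi$ and $\phi(x_0)=1$. It is nonempty \cite{S}, it is compact by Harnack's inequality, and $G$ acts on it by translation and normalization. By \cite{Ga}, the lamination $G\backslash(\M\times\mathcal E)$ carries an ergodic harmonic probability measure $m$, with positive harmonic densities $k_\phi$.

Kaimanovich's inequality \cite{K2}
$$k(m):=\int\|\nabla\ln k_\phi\|^2dm\le h$$
holds here as it does on $X_M$. Indeed, $k(m)$ is the almost sure limit of $\frac1t\ln\big(k_\phi(X_0)/k_\phi(X_t)\big)$, and for $t\ge1$ the elliptic and parabolic Harnack inequalities give
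$$\wt p(t,x,y)k_\phi(x)\le C\int\wt p(t+1,z,y)k_\phi(z)\,dz\le Ck_\phi(y).$$

The function $f=\ln\phi$ satisfies $\D f=-\lambda-\|\nabla f\|^2$, and $\nabla f$ defines a leafwise vector field on the lamination. Integration by parts gives $\int\D f\,dm=-\int\langle\nabla f,\nabla\ln k_\phi\rangle\,dm$. Hence
$$\lambda=\frac14k(m)-\int\Big\|\nabla f-\frac12\nabla\ln k_\phi\Big\|^2dm .$$
If $4\lambda=h$, it follows that $\phi^2=k_\phi$ is harmonic for almost every $\phi$. For such a $\phi$ we get $\|\nabla f\|^2=\lambda$ and $\D f=-2\lambda$. So $-f/\sqrt\lambda$ is $1$-Lipschitz and has Laplacian $2\sqrt\lambda=\sqrt h$. By It\^o's formula, the expectation of $d(X_0,X_t)$ is at least $t\sqrt h$. Thus $\ell^2\ge h$, and equality holds in (\ref{main}). \qed

\section{Proof of Theorem D}

Let $(S_i,g_i)$, $i=1,2,3$, be closed surfaces of curvature $-1$. Let $f$ be a nonconstant smooth function on $S_1$ with $2\cosh f<3$, and put
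$$a_1=3-2\cosh f,\qquad a_2=e^{f},\qquad a_3=e^{-f}.$$
On $M=S_1\times S_2\times S_3$ consider the metric
$$g=a_1^{-1}g_1+a_2^{-1}g_2+a_3^{-1}g_3 .$$
It tends to the product metric as $f\to0$. Its volume density with respect to the product metric is $(a_1a_2a_3)^{-1}=a_1^{-1}$. Since the $a_i$ depend only on the first variable, its Laplacian is
$$\D=a_1\D_1+a_2\D_2+a_3\D_3 .$$

Let $b_i$ be any Busemann function on the $i$-th factor of $\M=(\mathbb H^2)^3$, and put $\xi=(b_1+b_2+b_3)/\sqrt3$. As $a_1+a_2+a_3=3$, we have
$$\|\nabla\xi\|=1,\qquad\D\xi=\sqrt3 .$$
It\^o's formula gives $\ell\ge\sqrt3$.

Given $x,y\in\M$, we can choose the $b_i$ so that $b_i(y_i)-b_i(x_i)=d_{\mathbb H^2}(x_i,y_i)$. Hence $\sum_id_{\mathbb H^2}(x_i,y_i)\le\sqrt3\,d(x,y)$. The volume density is bounded, so balls of radius $R$ have volume $O(R^3e^{\sqrt3R})$, and $v\le\sqrt3$. Therefore $3\le\ell^2\le h\le v^2\le3$. Theorem C gives $4\lambda=3$.

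Finally, $g$ is a multiply warped product over $(S_1,a_1^{-1}g_1)$, and the warping function of $S_2$ is $w=e^{-f/2}$. The plane spanned by a unit vector $V$ tangent to $S_1$ and a vector tangent to $S_2$ has curvature $-\mathrm{Hess}\,w(V,V)/w$. Since $w$ is not constant, its Laplacian on $S_1$ is negative somewhere, so $g$ has some positive sectional curvature. A contractible symmetric space has nonpositive curvature. Hence $g$ is not locally symmetric. \qed

\end{document}
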